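\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\sF}{\mathsf F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbT}{\mathbb T}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Critical Potts dynamics on random regular graphs]{Critical slowdown of Glauber dynamics for the Potts model on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

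\begin{abstract}
On a random $d$-regular graph, Glauber dynamics for the ferromagnetic Potts model with $q\ge3$ states mixes in nearly linear time below the tree uniqueness threshold $\beta_u(q,d)$ and in exponential time above it. This threshold is the spinodal point of a first order phase transition. Cuff, Ding, Louidor, Lubetzky, Peres and Sly predicted that the two regimes are separated by a critical power law, as they are on the complete graph.

We establish this power law for all $q\ge3$ and $d\ge3$. At $\beta=\beta_u$ the relaxation time is $n^{4/3+o(1)}$, and in particular the mixing time is polynomial. At $\beta=\beta_u-\xi$ with $\xi\downarrow0$ the relaxation time is $n^{o(1)}\min\{n^{4/3},n+\xi^{-2}\}$, while at $\beta_u+\xi$ it is at least $n^{-O(1)}\exp(cn\xi^{3/2})$. The scaling window therefore has width $n^{-2/3+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction and Results}

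Fix integers $q\ge3$ and $d\ge3$, and let $G=(V,E)$ be a uniformly chosen simple $d$-regular graph on $n$ vertices. The ferromagnetic Potts model on $G$ at inverse temperature $\beta>0$ is the probability measure
\[
\mu(\sigma)\propto\exp\Big\{\beta\sum_{uv\in E}\one_{\sigma_u=\sigma_v}\Big\},\qquad \sigma\in\Omega=\{1,\dots,q\}^V .
\]
A step of the Glauber dynamics picks a uniform vertex and resamples its color from $\mu$ given all the other colors. The \emph{relaxation time} $\trel$ is the inverse spectral gap of this chain. The \emph{mixing time} $\tmix$ is the number of steps needed to come within total variation distance $1/4$ of $\mu$ from the worst initial state. Since $\min\mu\ge e^{-Cn}$, the two are related by (see \cite[Chapter 12]{LP})
\begin{equation}\label{e:relmix}
(\trel-1)\log2\le\tmix\le Cn\,\trel .
\end{equation}

On the complete graph, Cuff, Ding, Louidor, Lubetzky, Peres and Sly \cite{CDLLPS} showed that the dynamics slows down at the spinodal point, where the ordered phases become metastable. The mixing time has order $n\log n$ below that point, has order $n^{4/3}$ at it, and is exponential above it. They predicted that this critical slowdown also takes place on other mean-field geometries, such as random regular graphs. The fast and the slow regimes on those graphs are now known. This paper treats the critical point and its vicinity.

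\subsection{Results}
The role of the spinodal point is played by the uniqueness threshold $\beta_u=\beta_u(q,d)$ of the $d$-regular tree,
\begin{equation}\label{e:betau}
e^{\beta_u}=1+\inf_{y>1}\frac{(y-1)(y^{d-1}+q-1)}{y^{d-1}-y}.
\end{equation}
``With high probability'' refers to the choice of $G$, as $n\to\infty$ with $dn$ even.

\begin{bigthm}\label{t:crit}
Let $q\ge3$ and $d\ge3$. At $\beta=\beta_u(q,d)$, with high probability,
\[
\trel=n^{4/3+o(1)} .
\]
In particular $n^{4/3-o(1)}\le\tmix\le n^{7/3+o(1)}$.
\end{bigthm}

Next let the temperature depend on $n$:
\[
\beta=\beta_u(q,d)-\xi,\qquad \xi=\xi(n)\to0 .
\]

\begin{bigthm}\label{t:near}
Let $q\ge3$ and $d\ge3$, and suppose that $\xi\ge-n^{-2/3-a}$ for some fixed $a>0$. With high probability,
\[
\trel=n^{o(1)}\min\big\{n^{4/3},\ n+\xi^{-2}\big\}.
\]
\end{bigthm}

Theorem \ref{t:crit} is the case $\xi=0$, combined with \eqref{e:relmix}. On the other side of $\beta_u$ a barrier appears at the same scale.

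\begin{bigthm}\label{t:super}
Let $q\ge3$ and $d\ge3$. There are $C,c>0$ such that if $\xi<0$, then with high probability
\[
\trel\ge n^{-C}\exp\big(cn|\xi|^{3/2}\big).
\]
\end{bigthm}

Thus the critical window has width $n^{-2/3+o(1)}$, and both exponents agree with those found in \cite{CDLLPS}, for every degree and every number of colors.

The exponent $4/3$ is identified here for the relaxation time. We expect it to be the exponent of the mixing time as well, but our upper bound on $\tmix$ loses the factor $n$ in \eqref{e:relmix}. We also do not address cutoff below $\beta_u$.

\subsection{Related work}
The threshold \eqref{e:betau} goes back to H\"aggstr\"om \cite{H}. On a random regular graph the ordered phases become dominant only at a strictly larger value of $\beta$ \cite{GSVY}, so nothing happens to typical configurations at $\beta_u$. Coja-Oghlan, Galanis, Goldberg, Ravelomanana, \v Stefankovi\v c and Vigoda \cite{CO} proved that $\tmix=e^{\Omega(n)}$ for fixed $\beta>\beta_u$, and conjectured rapid mixing for $\beta\le\beta_u$. For fixed $\beta<\beta_u$, Blanca and Gheissari \cite{BG} proved optimal mixing of the random-cluster dynamics. Recently Blanca, Gheissari, Park and Zhang \cite{BGPZ} showed that the Potts Glauber dynamics mixes in $n(\log n)^{\kappa}$ steps in that range, with $\kappa$ depending on $\beta$. Their proof uses uniqueness on the tree, which fails at $\beta_u$. We know of no earlier polynomial upper bound at $\beta_u$, and of no earlier lower bound of the form $n^{1+c}$.

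Critical power laws are better understood for continuous transitions. For the Ising model they were established on trees \cite{DLP} and on $\mathbb Z^2$ \cite{LS}, and they hold for two-spin systems at the tree uniqueness threshold \cite{BD,CCYZ}. The latter results rest on correlation bounds that are uniform over external fields or pinnings. For the Potts model such bounds can fail even below $\beta_u$ \cite{BGPZ}. Moreover, the slowdown at $\beta_u$ is caused by a set of exponentially small measure.

Several of our tools have known sources. The use of distributions with small Dirichlet form as approximate Gibbs measures follows \cite{LMRRW,BGPZ}. The plan of Section \ref{s:para}, which is to show that such a distribution has small random-cluster components and then to recolor them site by site, is that of \cite{BGPZ}. The expansion in Section \ref{s:drift} starts from the reparametrization behind the loop series of Chertkov and Chernyak \cite{CC}, and is in the spirit of the Kirkwood--Salsburg equations. Lemma \ref{l:tree} is a variant of the robust non-reconstruction bound of \cite{JM}. Lemma \ref{l:lowerZ} is a local form of the Bethe lower bound for attractive models (cf.\ \cite{R}), and the first moment in Lemma \ref{l:upperZ} is the one studied in \cite{GSVY}.

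\subsection{Proof Ideas}
On the complete graph the color proportions form a Markov chain. Near the spinodal state, one coordinate $z$ of this chain has a drift proportional to $-(\xi+z^2)$, and this competes with the noise when $|z|\approx n^{-1/3}$. To see the same effect on $G$ we must compute the drift up to an error much smaller than $n^{-2/3}$, although the proportions are no longer Markovian. Comparing a neighborhood of radius $\gamma\log n$ with a tree gives only an accuracy of $n^{-c\gamma}$.

Suppose that $f$ has a small Dirichlet form, and let $\nu\propto f^2\mu$. We first show, by running belief propagation from a sample of $\nu$, that $\nu$ may be assumed to be polynomially close to a single phase at almost every vertex.

The main step rules out the ordered phases. We lift $\nu$ to the tree by a random covering map. Two given vertices of the tree have the same image with probability $n^{-1+o(1)}$, even if their distance is a large multiple of $\log n$. So the lifted measure satisfies the Gibbs equations very accurately for functions of boundedly many spins, even when these spins are far apart. In a suitable basis the equations describe particles that perform non-backtracking walks and occasionally branch. The drift is expressed by two adjacent particles. We let them walk until they are independent and uniform in $G$, at which point their correlation is the second moment of an empirical average. This is the term $z^2$. Each branching gains a power of $n$ by the first step, so finitely many orders suffice. The drift bound confines $\nu$ to a window narrower than $n^{-1/3}$. On such a window one can add an external field of size $n^{-2/3}$ at bounded cost, and the drift bound for the new measure gives a contradiction.

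In the disordered phase a comparison with subcritical percolation shows that $f$ is nearly constant. Finally, the lower bounds on $\trel$ come from a comparison of the ordered phase at $\beta_u$ with \emph{critical} percolation on $G$.

\subsection{Organization}
Section \ref{s:prelim} collects facts about the tree recursion, the random graph and the Dirichlet form. Section \ref{s:mess} localizes a function of small energy to one phase. The ordered phases are analyzed in Section \ref{s:drift} and the disordered phase in Section \ref{s:para}. Theorem \ref{t:super} is proved in Section \ref{s:super}, and Theorem \ref{t:near} in Section \ref{s:near}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Throughout, $\beta\to\beta_u$ and $n$ is large. We fix a small $\gamma>0$ and put $R=\lfloor\gamma\log n\rfloor$. The letters $C,c$ denote positive constants, which may depend on parameters that are fixed as $n\to\infty$. The constants in the exponents of $n^{C\gamma}$ and $e^{-cR}$ depend only on $q$ and $d$. We write $\mu(f)$ for an expectation, $\KL$ for relative entropy, and $S(\sigma)$ for the vector of color proportions. The \emph{cycle rank} of a graph is the number of edges outside a spanning forest.

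The \emph{children} of a directed edge $e=(v,u)$ are the $d-1$ edges $(u,w)$ with $w\ne v$. Descendants are counted with multiplicity, one for each non-backtracking path. For a function $X$ on directed edges, $PX(e)$ is the average of $X$ over the children of $e$. The operator $P$ is doubly stochastic. The mean $\bar X$ and the norms $\|X\|_p$ refer to the uniform probability measure on directed edges.

\subsection{The Tree Recursion}
Put $b=e^\beta$. For $t\ge0$ let $x=(e^t,1,\dots,1)$ and $y_a=\sum_{a'}b^{\one_{a=a'}}x_{a'}$, so that $y_1=be^t+q-1$ and $y_2=e^t+b+q-2$. Define
\[
\pi(a)=\frac{x_ay_a}{x\cdot y},\qquad K(a,a')=\frac{(x\cdot y)\,b^{\one_{a=a'}}}{y_ay_{a'}},\qquad H(t)=t-(d-1)\log\frac{y_1}{y_2}.
\]
Then $K(a,a')\pi(a')$ is a stochastic matrix, reversible for $\pi$. Formula \eqref{e:betau} says that $\beta_u$ is the supremum of those $\beta$ for which $H>0$ on $(0,\infty)$. Let $\pi^h(a)\propto\pi(a)e^{-h\one_{a=1}}$ and $K_{uv}=K(\sigma_u,\sigma_v)$. As $G$ is $d$-regular, for every $t$ the Potts measure can be written as
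\begin{equation}\label{e:frame}
\mu(\sigma)\propto\prod_{v\in V}\pi^h(\sigma_v)\prod_{uv\in E}K_{uv}
\end{equation}
with $h=H(t)$.

Let $\chi_1,\dots,\chi_{q-1}$ be an orthonormal basis of the mean-zero functions in $L^2(\pi)$, with $\chi_1$ a positive multiple of $\one_{\{1\}}-\pi(1)$. Direct computation gives
\begin{equation}\label{e:K}
K(a,a')=1+\sum_i\theta_i\chi_i(a)\chi_i(a'),\qquad
\theta_1=\theta:=\frac{(b-1)(b+q-1)e^t}{y_1y_2},\qquad \theta_i=\frac{b-1}{y_2}\quad(i\ge2).
\end{equation}
Here $0<\theta_2\le\theta$, with strict inequality if $t>0$. Equivalently, if $[a]$ denotes the class of $a$ in the partition $\{1\},\{2,\dots,q\}$, then
\begin{equation}\label{e:perc}
K=(1-\theta)+(\theta-\theta_2)K^{(1)}+\theta_2K^{(2)},\qquad K^{(1)}=\frac{\one_{[a]=[a']}}{\pi([a])},\quad K^{(2)}=\frac{\one_{a=a'}}{\pi(a)} .
\end{equation}

\begin{prop}\label{p:H}
We have $H'=1-(d-1)\theta$. At $\beta=\beta_u$, $H'(0)>0$ and $H\ge0$ has exactly one positive zero $t_*$. At $t_*$ we have $H'=0$, $H''>0$ and $\pi(1)>1/2$.
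\end{prop}

\begin{proof}
The probabilities of moving to color $1$, from color $1$ and from any other color, are $p_1=be^t/y_1$ and $p_2=e^t/y_2$. We have $\theta=p_1-p_2=(\log(y_1/y_2))'$. The function $(\log\theta)'=1-p_1-p_2$ is strictly decreasing, and it is positive at $0$ because $q\ge3$. By reversibility it is negative exactly when $\pi(1)>1/2$.

At $\beta_u$ we have $H\ge0=H(0)$ and $H''(0)<0$, so $H'(0)>0$. As $H\to\infty$, the definition of $\beta_u$ yields a zero $t_*>0$, and $H'(t_*)=0$. By Rolle's theorem $H'$ also vanishes in $(0,t_*)$. So $t_*$ is the larger of the two zeros of $H'$, and $\theta'(t_*)<0$.
\end{proof}

For $\beta$ near $\beta_u$ let $t_\beta$ be the zero of $H'$ near $t_*$. Since $\partial_\beta H<0$ for $t>0$,
\begin{equation}\label{e:hxi}
H(t_\beta)=(c+o(1))\,\xi .
\end{equation}
We use two \emph{frames}. In the \emph{disordered frame}, $t=h=0$ and $(d-1)\theta\le1-c$. In the \emph{ordered frame}, $t=t_\beta$ and $(d-1)\theta=1$. In the ordered frame we allow any $h=o(1)$, and $\mu$ then denotes the measure \eqref{e:frame}.

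\subsection{Messages}
Fix a frame. Identify functions on colors modulo constants with mean-zero elements of $L^2(\pi)$, and denote the norm by $|\cdot|$. Belief propagation is the map $\cB X=P\,\sF(X)$, where
\[
\sF(x)=-h\one_{\{1\}}+(d-1)\log\sum_aK(\cdot,a)\pi(a)e^{x(a)} .
\]
For $\sigma\in\Omega$ and $e=(v,u)$ define the \emph{messages}
\[
X^1(e)=-h\one_{\{1\}}+\sum_{w\sim u,\,w\ne v}\log K(\cdot,\sigma_w),\qquad X^{r+1}=\cB X^r .
\]
If the descendants of $e$ form a tree down to depth $r$, then $\pi e^{X^r(e)}$ is proportional to the law of $\sigma_u$ in that tree given the spins at distance $r$ from $u$. All messages lie in a fixed ball, and we only apply $\cB$ to functions with values in that ball. When $h=H(t_\beta)$, the messages in the two frames differ by the constant $t_\beta\one_{\{1\}}$.

The derivative $\Theta=D\sF(0)$ is symmetric with eigenvalues $(d-1)\theta_i\le1$. Hence
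\begin{equation}\label{e:sup}
|\sF(x)|\le|x|+C|x|^2+C|h| .
\end{equation}
By Birkhoff's theorem, $\sF/(d-1)$ strictly contracts $\osc x=\max x-\min x$. So there is $\tau<1$ such that
\begin{equation}\label{e:leaf}
\text{changing $X$ at one depth-$j$ descendant of $e$ changes $\cB^jX(e)$ by at most $C\tau^j$.}
\end{equation}

\subsection{The Random Graph}
Each of the following holds with high probability, and we assume them from now on.
\begin{enumerate}
\item[(G1)] $\|P^jX-\bar X\|_2\le C\lambda^j\|X\|_2$ for all $j$ and $X$, where $\lambda=\lambda(d)<1$.
\item[(G2)] For fixed $\epsilon>0$, every set of $k\le c(\epsilon)n$ vertices spans at most $(1+\epsilon)k$ edges.
\item[(G3)] For fixed $j\ge2$, every connected subgraph of cycle rank $j$ has at least $c(d)j\log n$ edges. In particular, balls of radius $c'(d)\log n$ contain at most one cycle.
\item[(G4)] A stationary non-backtracking walk of length $\log^2n$ is self-avoiding with probability at least $1-n^{-1}\log^5n$.
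\item[(G5)] For fixed $\vartheta<1/(d-1)$, $\sum_\Gamma|\Gamma|\vartheta^{|\Gamma|}\le\log\log n$, where $\Gamma$ runs over the cycles of $G$.
\end{enumerate}
Property (G1) follows from Friedman's theorem \cite{F} and the unitary block decomposition of the non-backtracking operator in \cite{LuP}. The others are first moment estimates in the configuration model \cite{W}. For (G3), a graph with $k=O(\log n)$ edges and cycle rank $j$ has at most $C^kn^{1-j}$ copies in expectation, and $O(k^{3j})$ such connected graphs have minimum degree at least two. For (G4), the averaged probability of a self-intersection is $O(n^{-1}\log^4n)$. For (G5), the expected number of $k$-cycles is $O((d-1)^k)$.

\subsection{Functions of Small Energy}
Let $\mu_U$ denote conditional expectation given the spins outside $U\subseteq V$, and let $\Var_U$ be the corresponding variance. Put $\cE_U(f)=\sum_{v\in U}\mu(\Var_{\{v\}}f)$ and $\cE=\cE_V$. Then $\trel=n/\gap$, where $\gap=\min_f\cE(f)/\Var_\mu f$. Up to constants, $\cE(f)$ equals $\sum\mu(\sigma)(f(\sigma)-f(\sigma'))^2$, summed over pairs that differ at one vertex. For $f\ge0$, not identically zero, set
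\[
I=I(f)=\frac{\cE(f)}{\mu(f^2)},\qquad \nu=\frac{f^2\mu}{\mu(f^2)} .
\]
We normalize $\mu(f^2)=1$.

\begin{lem}\label{l:dlr}
If $U$ induces a forest and $|g|\le1$, then
\[
|\nu(g)-\nu(\mu_Ug)|\le C|U|^C\sqrt{\cE_U(f)} .
\]
If also $g\ge0$, then $\nu(g)\le2\nu(\mu_Ug)+C|U|^C\cE_U(f)$.
\end{lem}

\begin{proof}
A forest of bounded degree has cutwidth $O(\log|U|)$. The canonical path bound of \cite{BKMP} therefore gives $\mu(\Var_Uf)\le C|U|^C\cE_U(f)$. Let $\tilde f=(\mu_Uf^2)^{1/2}$. Then $\nu(\mu_Ug)=\mu(\tilde f^2g)$ and $\mu((f-\tilde f)^2)\le2\mu(\Var_Uf)$. The two claims follow from Cauchy--Schwarz and from $f^2\le2\tilde f^2+2(f-\tilde f)^2$.
\end{proof}

We will often replace $f$ by $\zeta f$, where $0\le\zeta\le1$. If changing one spin changes $\zeta$ by at most $a$, then
\begin{equation}\label{e:cut}
\cE(\zeta f)\le C\cE(f)+Cna^2\,\nu(\text{some change of one spin alters }\zeta).
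\end{equation}

\section{Concentration of the Messages}\label{s:mess}

Let $\eta=e^{-c_0R}$, where $c_0=c_0(q,d)>0$ is sufficiently small. We say that $f\ge0$ is \emph{centered} in a frame if $|h|\le\eta^2$ and $\|X^R\|_2\le\eta$ on the support of $f$. In this section we show that a function of small energy can be made centered, and that its messages are then $O(\eta)$ at almost every edge.

\subsection{Contraction of Belief Propagation}

\begin{lem}\label{l:contr}
There are $\ell$ and $\delta>0$, depending only on $q$ and $d$, such that the following holds in either frame. If $\|X'\|_\infty\le\delta$ and $\|X-X'\|_2\le\delta$, then
\[
\cB^\ell X=\cB^\ell X'+x+Y,
\]
where $x$ is a constant, $|x|\le\|X-X'\|_2$ and $\|Y\|_2\le\frac12\|X-X'\|_2$.
\end{lem}

\begin{proof}
Take a small $\alpha>0$, and put $\ell=\lceil\alpha^{-1/2}\rceil$ and $L=\lceil2\log\alpha/\log\tau\rceil$. The number $\delta$ is chosen after $\alpha$, and the constants $C$ in this proof do not depend on $\alpha$. Let $A=\{|X|>\alpha/2\}$ and $A_s=\{|\cB^sX|>\alpha\}$. Then $\|\one_A\|_2\le4\|X-X'\|_2/\alpha$. We claim that
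\begin{equation}\label{e:As}
|A_s|\le C^L2^{-s/L}|A|\qquad(0\le s\le\ell).
\end{equation}

For a set $A'$ of directed edges, let $\Gamma(A')$ be the set of edges with at least two depth-$L$ descendants in $A'$. Suppose that all but at most one of the depth-$L$ descendants of $e$ carry values of norm at most $\alpha'\le\alpha$. By \eqref{e:sup} and \eqref{e:leaf}, after $L$ steps the value at $e$ has norm at most $\alpha'+CL\alpha^2$. Since $C\ell\alpha^2<\alpha/2$, every edge of $A_s$ is within distance $L$ of $\Gamma^k(A)$, where $k=\lfloor s/L\rfloor$. It suffices to show that $|\Gamma^k(A)|\le C^L2^{-k}|A|$, and we may assume $k\ge3$.

Apply (G2) to each component of the $(\ell+1)$-neighborhood of $A$. If $\delta$ is small, we can delete edges so that each remaining component has at most one cycle, and so that at most $2^{-\ell}|A|$ directed edges are within distance $\ell+1$ of a deleted edge. Root each component at its cycle, or at a vertex if it is a tree. Let $e\in\Gamma^k(A)$ be far from the deleted edges. It has four descendants in $\Gamma^{k-2}(A)$ at depth $2L$. A non-backtracking path that steps away from the root keeps doing so, and at most two paths of a given length from $e$ never step away. So one of the four descendants points away from the root. Within distance $L$ below it there is a vertex with two subtrees that each contain at least $2^{k-3}$ elements of $A$. There are at most $|A|/2^{k-3}$ such vertices, and $e$ is within distance $3L$ of one of them. This proves \eqref{e:As}.

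Let $\Delta_s=\cB^sX-\cB^sX'$. By \eqref{e:sup}, $\|\cB^sX'\|_\infty\le\alpha$ for $s\le\ell$. Hence, pointwise,
\[
|\Delta_{s+1}-P\Theta\Delta_s|\le CP\big(\alpha|\Delta_s|+\one_{A_s}\big).
\]
Iterating, and using $\alpha\ell\le1$, we get
\[
|\Delta_\ell-P^\ell\Theta^\ell\Delta_0|\le C\alpha\ell\,P^\ell|\Delta_0|+C\sum_{s<\ell}P^{\ell-s}\one_{A_s}.
\]
By (G1), $\|P^{\ell-s}\one_{A_s}\|_2\le(C\lambda^{\ell-s}+\|\one_{A_s}\|_2)\|\one_{A_s}\|_2$. The factor $C^L$ in \eqref{e:As} is bounded by a fixed power of $1/\alpha$, whereas $\lambda^{\ell-s}2^{-s/2L}\le e^{-c\ell/L}$ is smaller than any power of $\alpha$. So for small $\alpha$ and $\delta$ the last sum has norm at most $\alpha^2\|\one_A\|_2\le4\alpha\|\Delta_0\|_2$. Take $x=\Theta^\ell\bar\Delta_0$. Then $\|Y\|_2\le C(\lambda^\ell+\sqrt\alpha)\|\Delta_0\|_2$.
\end{proof}

\subsection{Localization to One Phase}

\begin{prop}\label{p:loc}
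Let $\mu$ be the Potts measure, with $\xi\ge-n^{-1/2}$, and let $f\ge0$ satisfy $I(f)\le1$. There is $\zeta:\Omega\to[0,1]$ with
\[
I(\zeta f)\le CI(f)+n^{-1+C\gamma}
\]
such that, after a permutation of the colors, $\zeta f$ is centered in the disordered frame or in the ordered frame with $h=H(t_\beta)$. This holds even with $\eta/2$ in place of $\eta$.
\end{prop}

\begin{proof}
\emph{Step 1: bounded depth.} Let $\mathcal X=\{0\}\cup\{t_*\one_{\{a\}}:1\le a\le q\}$, and fix $\delta_1>0$. We claim that there is $r_1$ such that for every $\sigma$, in the disordered frame,
\begin{equation}\label{e:step1}
\|X^r-x\|_1\le\delta_1\quad\text{for some $r\le r_1$ and some $x\in\mathcal X$.}
\end{equation}
By continuity we may take $\beta=\beta_u$. Then $\sF(x)(a)=(d-1)\log(\sum_{a'}e^{x(a')}+(b-1)e^{x(a)})$. Given $\osc x=t$, the oscillation of $\sF(x)$ is largest exactly when all coordinates of $x$ but one are minimal, and it then equals $t-H(t)$. Thus $\osc\sF(x)\le\osc x$, with equality only on $\mathcal X$, which consists of fixed points.

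It follows that the mean $o_r$ of $\osc X^r$ is non-increasing in $r$. Moreover, the continuous function
\[
\frac1{d-1}\sum_{i=1}^{d-1}\osc x_i-\osc\sF\Big(\frac1{d-1}\sum_{i=1}^{d-1}\sF(x_i)\Big)
\]
is nonnegative and vanishes only if $x_1=\dots=x_{d-1}\in\mathcal X$. Evaluated at the values of $X^r$ on the children of a uniform edge, its mean is at most $o_r-o_{r+2}$.

Fix $j$ with $C\lambda^j\le1/2$ in (G1), and choose $r\le r_1$ with $o_r-o_{r+j+2}\le C/r_1$. In each of the $j$ steps after $r$, the children of most edges carry values near a common point of $\mathcal X$. So, up to errors that vanish as $r_1\to\infty$, the function $X^{r+j}$ equals $P^jX^r$ and has the same variance as $X^r$. By (G1) this variance is small, and \eqref{e:step1} follows.

For some pair $(r_0,x)$, the event in \eqref{e:step1} has $\nu$-probability at least $1/((q+1)r_1)$. Permute the colors and pass to the frame corresponding to $x$. One spin changes each $\|X^r\|_1$ with $r\le R+1$ by at most $n^{-1+C\gamma}$. By \eqref{e:cut}, multiplying $f$ by a piecewise linear function of $\|X^{r_0}\|_1$ makes $\|X^{r_0}\|_1\le C\delta_1$ on the support, at the cost allowed in the statement. We will make two more cutoffs of this kind, and $\nu$ always refers to the current function.

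\emph{Step 2: all depths up to $R+1$.} Let $uv$ be a uniform edge and let $U$ be the set of vertices within distance $R$ of it. By (G4), $U$ and its neighbors form a tree except with probability $n^{-1+C\gamma}$. By Lemma \ref{l:dlr}, resampling the spins of $U$ from $\mu$ changes $\nu$ by at most $n^{-1/4}$ in total variation, on average over $uv$. After the resampling, the laws
\[
M_r(a,a')\propto\pi(a)e^{X^r(v,u)(a)}K(a,a')\pi(a')e^{X^r(u,v)(a')},\qquad r\le R+1,
\]
are the conditional laws of $(\sigma_u,\sigma_v)$ given the spins at distance at least $r$. They therefore form a reverse martingale. Also, $M_r$ is a bi-Lipschitz function of the two messages. Doob's $L^2$ inequality gives $\nu(\max_{r_0\le r\le R+1}\|X^r\|_1)\le C\sqrt{\delta_1}$. If $\delta_1$ is small, a second cutoff makes $\|X^r\|_2$ smaller than any prescribed constant on the support, for all $r_0\le r\le R+1$.

\emph{Step 3: polynomial accuracy.} Lemma \ref{l:contr}, applied with the constant $X'=\bar X^r$, gives $\|X^r-\bar X^r\|_2\le Ce^{-cr}$. Hence $\bar X^{r+1}=\sF(\bar X^r)+O(e^{-cr})$. In the disordered frame $\sF$ is a contraction near $0$, so $\|X^R\|_2\le Ce^{-cR}$ and we are done.

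In the ordered frame, $\sF$ preserves the axis spanned by $\one_{\{1\}}$, and near $0$ it contracts the distance to this axis, because $(d-1)\theta_2<1$. Hence $\bar X^r=z_r\one_{\{1\}}+O(e^{-cr})$, with
\[
z_{R+1}=z_R-H(t_\beta+z_R)+O(e^{-cR}),\qquad H(t_\beta+z)\ge h+cz^2 .
\]
The edge average of $\sum_{a'}M_r(1,a')$ equals $m(z_r)+O(e^{-cr})$, for a smooth function $m$ with $m'>0$. The martingale property gives $\nu(m(z_R)-m(z_{R+1}))=O(e^{-cR})$. Since $h\ge-Cn^{-1/2}$, we obtain $|h|+\nu(z_R^2)\le Ce^{-cR}$. So $\nu(\|X^R\|_1)\le Ce^{-cR/2}$, and a third cutoff completes the proof.
\end{proof}

\subsection{The Number of Atypical Edges}
Centering is an $\ell^2$ statement, and it allows $n^{1-c\gamma}$ edges to carry large messages. We need to reduce this number to $n^{C\gamma}$. We start with an estimate on the tree.

\begin{lem}\label{l:tree}
Let $|h|\le\eta^2$ and $\eta\le s\le C\eta$. Sample spins on the $(d-1)$-ary tree of depth $R$ from \eqref{e:frame}, with the weight $\pi^h$ at each leaf $w$ replaced by $\pi e^{Y_w}$, where $|Y_w|\le s$. Then the message $X^R$ at the root satisfies $|X^R|\le2s$ with probability at least $1-n^{-3}$.
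\end{lem}

\begin{proof}
By \eqref{e:sup}, the messages obtained by propagating $Y$ have norm at most $3s/2$. For a vertex $u$, consider the model on the subtree of $u$. Let $\Delta_u$ be the conditional law of $\sigma_u$ given the leaf spins, minus its unconditional law. It has mean zero. Fix $p\ge2$, and let $\epsilon_j$ be the largest $L^p$ norm of $\Delta_u$ over vertices at height $j$.

Fix a large $k$. The vector $\Delta_u$ is a smooth function $\Psi$ of the vectors $\Delta_w$ at the vertices $k$ levels below $u$, and $\Psi(0)=0$. Let $\Psi_w$ be its restriction to the single argument $\Delta_w$. Then
\[
\Big|\Delta_u-\sum_w\Psi_w(\Delta_w)\Big|\le C_k\sum_{w\ne w'}|\Delta_w||\Delta_{w'}|,\qquad |\Psi_w(\Delta_w)|\le C(d-1)^{-k}|\Delta_w| .
\]
The second bound holds because $\Delta_w$ reweights the measure by a function of $\sigma_w$, and the correlations between $\sigma_u$ and $\sigma_w$ are at most $C\theta^k+o(1)$.

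Given the spins $\sigma_w$, the $\Delta_w$ are independent. By Bayes' formula, the law of $\Delta_w$ has density $1+O(|\Delta_w|)$ with respect to its law in the subtree model. So $\Psi_w(\Delta_w)$ has conditional mean $O(\epsilon_j^2)$, where $j$ is the height of $w$. The Marcinkiewicz--Zygmund inequality yields
\[
\epsilon_{j+k}\le C_p(d-1)^{-k/2}\epsilon_j+C_{p,k}\,\epsilon_j^2 .
\]
By \eqref{e:perc}, when $Y=0$ and $h=0$ the root influences the leaves only through percolation with parameter $\theta\le1/(d-1)$, which dies out. By continuity, $\epsilon_j$ is as small as we wish for large fixed $j$ and large $n$. The recursion now gives $\epsilon_R\le C(d-1)^{-R/4}$. As $c_0$ is small, Markov's inequality with a large $p$ finishes the proof.
\end{proof}

Let $R'=R+\ell\lceil C_1R\rceil$, with $C_1=C_1(q,d)$ large. Call a directed edge \emph{regular} if the non-backtracking paths that begin with it, of length at most $R+R'+2$, form a tree in $G$. By (G4), at most $n^{C\gamma}$ edges are irregular. By (G3),
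\begin{equation}\label{e:two}
\text{an edge has at most two irregular descendants at each depth $j\le R'$,}
\end{equation}
since a path that ends at such a descendant must head for the unique nearby cycle and then follow it.

\begin{prop}\label{p:typ}
Let $f$ be centered in either frame. There is $C_2=C_2(\gamma)$ such that the expected number under $\nu$ of regular edges with $|X^R(e)|>C_2\eta$ is at most $n^{C\gamma}I+C/n$.
\end{prop}

\begin{proof}
For $\eta\le s\le C\eta$, let $N(s)$ be the number of regular edges with $|X^R|>s$. Fix $\sigma$ in the support of $f$. Obtain $X$ from $X^R$ by putting $0$ on the irregular edges, and $X'$ from $X$ by also putting $0$ where $|X|>s$. Then $\|X-X'\|_2\le\min\{\eta,C\sqrt{N(s)/n}\}$.

Apply Lemma \ref{l:contr} repeatedly, each time absorbing the constant $x$ into $X'$. For $j\le\lceil C_1R\rceil$ this gives $\cB^{j\ell}X=X'_j+Y_j$, with $\|Y_j\|_2\le2^{-j}\|X-X'\|_2$ and, by \eqref{e:sup},
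\[
\|X_j'\|_\infty\le s+2\eta+CRs^2\le4s .
\]
By \eqref{e:two} and \eqref{e:leaf}, $\|X^{R'}-\cB^{R'-R}X\|_\infty\le s$. Consequently
\begin{equation}\label{e:count}
\#\{e:|X^{R'}(e)|>6s\}\le Cs^{-2}4^{-C_1R}N(s).
\end{equation}

Now let $e=(v,u)$ be regular, and let $U$ consist of the vertices in its tree at distance less than $R+R'$ from $u$. Condition on the spins outside $U$. Under $\mu$, the spins down to depth $R$ have the law in Lemma \ref{l:tree} with $Y=X^{R'}$, up to a bounded density that accounts for $\sigma_v$. So the conditional probability that $|X^R(e)|>12s$ is at most $Cn^{-3}$, unless some depth-$R$ descendant of $e$ is counted in \eqref{e:count}. Apply the second part of Lemma \ref{l:dlr} and sum over $e$. For large $C_1$,
\[
\nu(N(12s))\le Cd^R\eta^{-2}4^{-C_1R}\nu(N(s))+n^{C\gamma}I+n^{-1}\le e^{-R}\nu(N(s))+n^{C\gamma}I+n^{-1}.
\]
Start from $N(\eta)\le dn$ and iterate $\lceil3/\gamma\rceil$ times.
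\end{proof}

\section{Drift Analysis in the Ordered Phase}\label{s:drift}

We work in the ordered frame, and write $\bar\chi=\frac1n\sum_v\chi_1(\sigma_v)$ and $h_\pm=\max\{\pm h,0\}$. The following is the main estimate of the paper.

\begin{prop}\label{p:drift}
If $f$ is centered in the ordered frame and $I\le1$, then
\[
h_++\nu(\bar\chi^2)\le Ch_-+n^{C\gamma}\big(\sqrt{I/n}+1/n\big).
\]
\end{prop}

In the proof, $\varepsilon=n^{C\gamma}(\sqrt{I/n}+1/n)$ for a suitable $C=C(q,d)$.

\subsection{Diagrams}
Let $\bbT$ be the disjoint union of two infinite $d$-regular trees. Let $\varpi:\bbT\to G$ be a random covering map. That is, independently in each copy, the root goes to a uniform vertex, and neighbors are then matched with neighbors by uniform bijections. For a function $\Phi$ of finitely many spins on $\bbT$, put
\[
\av\Phi=\mathbb E_\varpi\,\nu\big(\Phi(\sigma\circ\varpi)\big).
\]
Paths in $\bbT$ are mapped to stationary non-backtracking walks. So by (G4), if $u\ne v$ lie in different copies or within distance $\log^2n$, then
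\begin{equation}\label{e:coll}
\Pr(\varpi(u)=\varpi(v))\le n^{-1}\log^5n .
\end{equation}

A \emph{diagram} is a function
\[
\cD=\prod_{u\in M}\chi_{i(u)}(\sigma_u)\prod_{e\in F}K_e^{-1}.
\]
Here $F$ is a finite set of edges of $\bbT$, called \emph{cuts}, and $M$ is a set of endpoints of cuts, called \emph{marks}. We require that different marks lie in different components of $\bbT\setminus F$. The \emph{type} of the mark $u$ is $i(u)$, and the \emph{degree} of $\cD$ is $|M|$.

All our diagrams will be \emph{tame}, meaning that $|F|=O(1)$ and that cuts in the same copy of the tree are within distance $O(\log n)$. Constants may depend on these bounds, except for the exponent in $\varepsilon$. The basic example is
\[
\phi(e)=\chi_1(\sigma_u)/K_{uv},\qquad e=(v,u).
\]
The same formula defines $\phi$ on the directed edges of $G$, and $\av{\phi(e)}=\nu(\bar\phi)$.

\begin{lem}\label{l:apriori}
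A tame diagram of degree $k$ satisfies $|\av\cD|\le C(\eta^{k/2}+\varepsilon)$.
\end{lem}

\begin{proof}
Let $T$ be the union over the two copies of the subtrees spanned by the cuts, so that $|T|=O(\log n)$. Let $U$ be the set of vertices within distance $R$ of $T$. By \eqref{e:coll}, $\varpi$ is injective on $U$ and its neighbors, except with probability $n^{-1+C\gamma}$. Each vertex has a uniform image. So by Lemma \ref{l:dlr}, we may replace $\cD$ by its conditional expectation given the spins outside $\varpi(U)$, at a cost $O(\varepsilon)$. By Proposition \ref{p:typ}, outside an event of probability $O(\varepsilon)$, all edges leaving $T$ carry messages with $|X^R|\le C_2\eta$.

In that case the conditional law of the spins on $T$ is proportional to
\[
\prod_{v\in T}\pi(\sigma_v)g_v(\sigma_v)\prod_{e\in E(T)}K_e,\qquad g_v=1+O(\eta).
\]
On any tree, $\prod\pi\prod K$ is a probability measure with all marginals equal to $\pi$. So the normalizing constant is $1+o(1)$. After multiplication by $\cD$, the sum over spins factorizes over the components of $T\setminus F$. A component without a mark contributes $1+o(1)$. A component with a mark contributes $O(\eta\log n)$, since $\pi(\chi_i)=0$.
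\end{proof}

\subsection{Two Moves}
\emph{Healing.} Suppose that neither of the two components adjacent to the cut $uv$ contains a mark. By \eqref{e:K},
\[
K_{uv}^{-1}=1-\sum_i\theta_i\chi_i(\sigma_u)\chi_i(\sigma_v)K_{uv}^{-1}.
\]
Thus $\cD$ equals the diagram with this cut removed, plus a bounded linear combination of diagrams whose degree is larger by two.

\emph{Advancing.} Let $u$ be a mark of type $i$, and let $N$ be the set of its neighbors along uncut edges, so that $|N|\le d-1$. Add these edges to $F$, and compensate by replacing $\chi_i(\sigma_u)$ with
\[
g=\chi_i(\sigma_u)\prod_{w\in N}K_{uw}.
\]
Let $\pi^hg$ be the average of $g$ over $\sigma_u\sim\pi^h$. The Gibbs conditional law of $\sigma_u$ is proportional to $\pi^h\prod_{w\sim u}K_{uw}$, and under this law $(g-\pi^hg)\prod_{w\sim u}K_{uw}^{-1}$ has mean zero. This remains true in $G$ as long as no other vertex of the diagram has the same image as $u$. By \eqref{e:coll} and Lemma \ref{l:dlr} for a single vertex, replacing $g$ by $\pi^hg$ changes $\av\cD$ by $O(\varepsilon)$. By orthonormality,
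\begin{equation}\label{e:adv}
\pi g=\theta_i\sum_{w\in N}\chi_i(\sigma_w)+\sum_{\{w,w'\}\subseteq N}\sum_{j,j'}\theta_j\theta_{j'}\,\pi(\chi_i\chi_j\chi_{j'})\,\chi_j(\sigma_w)\chi_{j'}(\sigma_{w'})+\cdots,
\end{equation}
where the omitted terms involve at least three vertices of $N$. The difference $\pi^hg-\pi g$ has an expansion of the same kind, with coefficients $O(|h|)$ and constant term $\pi^h(\chi_i)$. Each term defines a diagram, because the vertices of $N$ now lie in different components.

\begin{lem}\label{l:walk}
A tame diagram of degree $k\ge2$ satisfies
\[
\av\cD=c_\cD\,\nu(\bar\phi^k)+\sum_{\cD'}a_{\cD'}\av{\cD'}+O\big((\varepsilon+|h|\eta^{1/2})\log n\big).
\]
Here $0\le c_\cD\le1$, the $\cD'$ are tame diagrams of degree greater than $k$, and $\sum|a_{\cD'}|=O(\log n)$. If some mark has type $i\ge2$, then $c_\cD=0$. If all marks have type $1$ and each marked component is adjacent to only one cut, then $c_\cD=1$.
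\end{lem}

\begin{proof}
Let $F_0$ be the set of cuts of $\cD$. Take $j_1=O(\log n)$ larger than the distance between any two of their endpoints in the same copy. By (G1), we can take $j_2=O(\log n)$ so that $\|P^{j_2}\phi-\bar\phi\|_\infty\le n^{-2}$ for every $\sigma$, and $((d-1)\theta_2)^{j_2}\le n^{-2}$.

Advance the first mark $j_1+j_2$ times, then do the same for the second mark, and so on. At each step we continue only with the first sum in \eqref{e:adv}, and then heal cuts for as long as possible. Since $|N|\theta_i\le1$, the diagrams with which we continue have nonnegative coefficients of total mass at most $1$. The terms set aside in one step are a bounded combination of diagrams of larger degree, an error $O(\varepsilon)$, and $O(|h|)$ times diagrams of degree at least $k-1\ge1$. The last kind is bounded by Lemma \ref{l:apriori}.

Each mark moves along a non-backtracking path inside its original component, and does not affect the components of the other marks. A cut adjacent to a marked component either belongs to $F_0$ or is the last edge crossed by that mark. All other cuts get healed. So there are never more than $|F_0|+k+d$ cuts, and all the diagrams are tame.

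After $j_1$ steps, the component of a mark is the entire branch ahead of it. Its last $j_2$ steps therefore average uniformly over descendants, with total weight $((d-1)\theta_i)^{j_2}$. At the end, the only cuts are the $k$ last edges crossed. If some type is not $1$, the total weight is at most $n^{-2}$. Otherwise we are left with a nonnegative combination, of total mass $c_\cD\le1$, of terms
\[
\Big\langle\prod_{m=1}^k(P^{j_2}\phi)(e_m)\Big\rangle=\nu(\bar\phi^k)+O(n^{-2}).
\]
In the last case of the statement $|N|=d-1$ at every step, and so $c_\cD=1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:drift}}
Put $v=\nu(\bar\phi^2)$. Call a quantity \emph{negligible} if it is $o(v+|h|)+O(n^{o(1)}\varepsilon)$. Fix an even $k_0\ge4$ with $\eta^{k_0/2}\le1/n$. By Lemma \ref{l:apriori}, tame diagrams of degree at least $k_0$ have value $O(\varepsilon)$. Downward induction on the degree, using Lemma \ref{l:walk}, shows that every tame diagram of degree at least $3$ satisfies
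\begin{equation}\label{e:deg3}
|\av\cD|\le(\log n)^C\big(\nu(|\bar\phi|^3)+\varepsilon+|h|\eta^{1/2}\big).
\end{equation}
Take $k_0$ edges that point into disjoint branches, and average the product of $\phi$ over their depth-$j_2$ descendants. This exhibits $\nu(\bar\phi^{k_0})$, up to $O(n^{-2})$, as an average of values of diagrams of degree $k_0$. Hence $\nu(\bar\phi^{k_0})=O(\varepsilon)$. For every $\Lambda\ge1$ we then have $\nu(|\bar\phi|^3)\le v/\Lambda+C\Lambda^{k_0}\varepsilon$. Taking $\Lambda$ to be a large power of $\log n$, we see that the right side of \eqref{e:deg3} is negligible, even after multiplication by $\log n$. By Lemma \ref{l:walk},
\begin{equation}\label{e:deg2}
\av\cD=c_\cD\,v+\text{negligible}\qquad\text{for tame $\cD$ of degree $2$.}
\end{equation}

Now advance the mark of the diagram $\phi(e)$ once, and examine the terms.
\begin{itemize}
\item There are $d-1$ terms of degree one, each with coefficient $\theta=1/(d-1)$. After healing, they sum to $\nu(\bar\phi)$ plus diagrams of degree three.
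\item By \eqref{e:deg2}, the terms of degree two sum to $\binom{d-1}2\theta^2\pi(\chi_1^3)\,v$, up to a negligible error. Since $\pi(1)>1/2$, we have $\pi(\chi_1^3)\le-c$.
\item The term of degree zero has coefficient $\pi^h(\chi_1)=-(c+o(1))h$. By healing and Lemma \ref{l:apriori}, its value is $1+o(1)$.
\end{itemize}
All other terms are negligible. The quantity $\nu(\bar\phi)$ cancels from the two sides, and we obtain
\[
a_1h+a_2v=o(v+|h|)+O(n^{o(1)}\varepsilon)
\]
with positive constants $a_1,a_2$. Hence $h_++v\le Ch_-+n^{o(1)}\varepsilon$.

Finally, $\nu(\bar\chi^2)=\av{\chi_1(\sigma_u)\chi_1(\sigma_{u'})}$, where $u$ and $u'$ are the roots of the two copies. For a neighbor $w$ of $u$, write $\chi_1(\sigma_u)=\chi_1(\sigma_u)K_{uw}\cdot K_{uw}^{-1}$. Expand $K_{uw}$ by \eqref{e:K}, and expand the products $\chi_1\chi_i$ in the basis $1,\chi_1,\dots,\chi_{q-1}$. This writes $\chi_1(\sigma_u)$ as a bounded combination of diagrams of degree one or two. Do the same at $u'$. Then \eqref{e:deg3} and \eqref{e:deg2} give $\nu(\bar\chi^2)\le Cv+\text{negligible}$, which completes the proof. \qed

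\section{Relaxation in the Disordered Phase}\label{s:para}

We work in the disordered frame, where $\theta=(b-1)/(b+q-1)$. Let $\bbP$ be the product measure under which $\omega\subseteq E$ is percolation with parameter $\theta$, and every vertex has an independent uniform label in $\{1,\dots,q\}$. Order the vertices, and define $\sigma$ by giving each cluster of $\omega$ the label of its first vertex.

\begin{prop}\label{p:para}
Fix $\epsilon>0$ and let $\gamma$ be small enough. If $f$ is centered in the disordered frame and $I\le n^{-\epsilon}$, then $\bbP(f(\sigma)>0)=1-o(1)$.
\end{prop}

Let $\hat\mu=\rho\,\bbP$, where the density $\rho$ is $\rho_0q^{\text{cycle rank of }\omega}$ and $\rho_0$ is a normalizing constant. Under $\hat\mu$, a pair $(\omega,\sigma)$ with $\sigma$ constant on clusters has probability proportional to $(b-1)^{|\omega|}$. This is the Edwards--Sokal coupling \cite{ES}. Put $\hat\nu=f(\sigma)^2\hat\mu$. Under $\hat\nu$ we have $\sigma\sim\nu$, and given $\sigma$ the monochromatic edges are open independently with probability $p=1-1/b$.

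\subsection{Shattering}
Let $L$ be a large power of $\log n$ and let $J$ be a large constant. Let $\cG$ be the decreasing event that every cluster has at most $L$ vertices and induces a subgraph of $G$ of cycle rank less than $J$. Let $N(\omega)$ be the number of edges $e$ with $\omega\cup\{e\}\notin\cG$.

\begin{lem}\label{l:shatter}
$\hat\nu(\cG^c)+\hat\nu(N\one_\cG)\le n^{C\gamma}(I+1/n)$.
\end{lem}

\begin{proof}
For $e=(v,u)$, let $Z_j(e)$ be the number of monochromatic non-backtracking paths of length $j$ that start at $u$ and do not first step to $v$. In the model on the tree with free boundary, $(Z_j)$ is a Galton--Watson process with binomial offspring of mean $(d-1)\theta/p<1/p$. Dominate it by one of mean $m\in(1,1/p)$. Then $Z_j/m^j$ has an exponential moment that is bounded uniformly in $j$.

Let $r=\lceil C\log\log n\rceil$ with $C$ large. Call a regular edge \emph{heavy} if $Z_j(e)>m^j\log^2n$ for some $j\le r$. On the free tree this has probability at most $n^{-3}$. Suppose that all regular depth-$r$ descendants of $e$ satisfy $|X^R|\le C_2\eta$. By \eqref{e:two}, the conditional law under $\mu$ of the first $r$ levels, given $\sigma_v$ and the spins at depth $r+R$, has bounded density with respect to the free law. Let $D$ be the set of endpoints of heavy edges. Lemma \ref{l:dlr} and Proposition \ref{p:typ} give
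\[
\nu(|D|)\le n^{C\gamma}(I+1/n).
\]

Fix $\sigma$, and give weight $p^j$ to each monochromatic non-backtracking path of length $j$ in $G\setminus D$. Split a path at its first regular edge and use \eqref{e:two}. The paths of length $r$ from any vertex then have total weight at most $Cr(pm)^r\log^2n\le\kappa^r$, for some $\kappa<1$. So the paths of length $j$ from any vertex have total weight at most $(\log n)^C\kappa^j$.

A cluster of $\omega$ in $G\setminus D$ is dominated in size by independent percolation on the tree of non-backtracking paths. Observed every $r$ generations, this is a branching process in which each individual has at most $d^r$ children and at most $1/2$ in expectation. By Azuma's inequality, all such clusters have at most $L/2$ vertices, except with probability $n^{-3}$.

Suppose that, after one edge is added, some cluster in $G\setminus D$ induces cycle rank at least $J$. Then $G\setminus D$ has a connected subgraph of cycle rank $J$ and minimum degree at least two, in which at most $J+1$ edges are closed. It is an edge-disjoint union of $O(J)$ non-backtracking paths, each of which is open or is a single edge. They can be listed so that each path after the first starts at an endpoint of an earlier one. By (G3), the expected number of such subgraphs is at most
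\[
n\sum_{k\ge cJ\log n}(k\log n)^{CJ}\kappa^k\le n^{-3}
\]
when $J$ is large.

Outside these two events, $\omega\notin\cG$ forces $D\ne\emptyset$. Also, on $\cG$ every edge counted by $N$ touches a cluster that meets $D$, so that $N\le dL|D|$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:para}}
A \emph{move} opens one edge or changes one label. It recolors at most one cluster $U$ of $\omega$, producing a coloring $\sigma'$. We first show that
\begin{equation}\label{e:moves}
\hat\mu\Big(\one_\cG\sum_{\text{moves}}(f(\sigma')-f(\sigma))^2\Big)\le n^{o(1)}I .
\end{equation}
On $\cG$, the vertices of $U$ can be ordered so that each initial segment is joined to the rest of $U$ by $O(\log L)$ edges. Recolor them in this order and apply Cauchy--Schwarz. With each intermediate coloring, associate the edge configuration obtained from $\omega$ by closing the edges between the two parts of $U$. This pair has $\hat\mu$-probability at least $L^{-C}\hat\mu(\omega,\sigma)$. Given the pair and the next vertex to be recolored, there are at most $L^{C\log L}$ possibilities for $(\omega,\sigma)$ and the move. Indeed, the closed edges can be restored one at a time, each touching the part of $U$ already recovered. As $L^{C\log L}=n^{o(1)}$, this proves \eqref{e:moves}.

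Since $\rho\ge\rho_0$, the Efron--Stein inequality, \eqref{e:moves} and Lemma \ref{l:shatter} give
\begin{equation}\label{e:ES}
\rho_0\Var_\bbP(f\one_\cG)\le n^{C\gamma}(I+1/n)\le n^{-c}.
\end{equation}
We compare this with $\rho_0\bbP(f^2\one_\cG)$. Let $Z$ be the number of clusters that induce a subgraph containing a cycle, and let $\nu'=\hat\nu(\cdot\mid\cG)$. On $\cG$, both the cycle rank of $\omega$ and the number of moves that change $\rho$ are at most $JZ$. Apply the log-Sobolev inequality for the product measure $\bbP$ to $f\sqrt\rho\,\one_\cG$. With \eqref{e:moves} and Lemma \ref{l:shatter}, it gives
\[
\KL(\nu'\|\bbP)\le o(1)+C_3\,\nu'(Z).
\]
The clusters counted by $Z$ contain disjoint cycles, each with at most one closed edge. By independence and (G5), for fixed $s$,
\[
\log\bbP(e^{sZ})\le e^s\sum_\Gamma|\Gamma|\theta^{|\Gamma|-1}\le C\log\log n .
\]
The entropy inequality $s\,\nu'(Z)\le\KL(\nu'\|\bbP)+\log\bbP(e^{sZ})$, with $s=C_3+1$, yields $\nu'(Z)\le C\log\log n$. By Jensen's inequality,
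\[
\rho_0\bbP(f^2\one_\cG)\ge\hat\nu(\cG)\,\nu'(q^{-JZ})\ge(\log n)^{-C}.
\]
Together with \eqref{e:ES}, this shows that $\bbP(f\one_\cG)^2=(1-o(1))\bbP(f^2\one_\cG)$. Cauchy--Schwarz completes the proof. \qed

\section{Mixing in the Supercritical Regime}\label{s:super}

\subsection{The Weight of the Ordered Phase}
Let $t\to t_*$ be such that $(d-1)\theta\le1$. Define the unnormalized measure $W(\sigma)=\prod_v\pi(\sigma_v)\prod_{uv}K_{uv}$. Let $B_r$ be the set of configurations for which $S(\sigma)$ is within Euclidean distance $r$ of $\pi$. If $r=o(1)$, then by the symmetry of the colors the Potts measure satisfies $\mu(B_r)\le1/q$.

\begin{lem}\label{l:lowerZ}
If $nr^3\to\infty$, then $W(B_r)\ge1/2$ for every $d$-regular graph.
\end{lem}

\begin{proof}
Expand each $K_{uv}$ by \eqref{e:perc}. This amounts to giving the edges independent labels $0,1,2$ with probabilities $1-\theta$, $\theta-\theta_2$, $\theta_2$. Choose a spanning forest of the edges with label $2$, and extend it to a spanning forest of the edges with nonzero label. The vertex factors and the forest factors define a probability measure under which the clusters are independent and each spin has law $\pi$. On its support all the remaining factors are at least $1$. So $W$ dominates the mixture of these measures over the labels.

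The clusters are those of percolation with parameter $\theta\le1/(d-1)$. Comparison with a critical branching process, as in \cite{NP}, shows that the cluster of a given vertex has more than $k$ vertices with probability at most $C/\sqrt k$. For $k$ a large multiple of $n^{2/3}$, such a cluster exists with probability at most $Cnk^{-3/2}\le1/4$. On the complementary event, the squared distance from $S(\sigma)$ to $\pi$ has expectation at most $C\sqrt k/n=o(r^2)$.
\end{proof}

\begin{lem}\label{l:upperZ}
With high probability, for all $m$ at Euclidean distance $z\le c$ from $\pi$,
\[
W(S=m)\le n^C\exp\big\{-n\big(cH'(t)z^2-Cz^3\big)\big\}.
\]
\end{lem}

\begin{proof}
Generate the configuration model by listing the half-edges in random order and pairing consecutive ones. If $S(\sigma)=m$, the listed colors are i.i.d.\ with law $m$, conditioned on an event of probability at least $n^{-C}$. Let $\varrho_*(a,a')=\pi(a)K(a,a')\pi(a')$. The method of types gives
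\[
\mathbb E\,W(S=m)\le n^C\max_\varrho\exp\Big\{n\Big((d-1)\KL(m\|\pi)-\frac d2\KL(\varrho\|\varrho_*)\Big)\Big\},
\]
where $\varrho$ runs over laws on pairs of colors whose two marginals average to $m$.

Let $g=\frac{d-1}d(m/\pi-1)$ and $\mathsf x=\pi((m/\pi-1)^2)$. By \eqref{e:K}, $g(a)+g(a')$ has mean zero and variance at most $2(1+\theta)\pi(g^2)$ under $\varrho_*$. Hence
\[
\KL(\varrho\|\varrho_*)\ge2m(g)-\log\varrho_*\big(e^{g(a)+g(a')}\big)\ge\frac{d-1}d\Big(1+\frac{H'(t)}d\Big)\mathsf x-Cz^3 .
\]
Also $\KL(m\|\pi)=\mathsf x/2+O(z^3)$. This bounds the expectation. The configuration model is simple with probability bounded away from zero, so Markov's inequality and a union bound over $m$ finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:super}}
We may assume that $n|\xi|^{3/2}\to\infty$. By Proposition \ref{p:H} and \eqref{e:hxi}, $H$ has a zero $t>t_\beta$ with $t\to t_*$ and $H'(t)\ge c\sqrt{|\xi|}$. For this $t$ we have $\mu\propto W$. Take $r$ to be a small multiple of $\sqrt{|\xi|}$. By Lemma \ref{l:upperZ}, the configurations from which the dynamics can leave $B_r$ in one step have weight at most $n^Ce^{-cnr^3}$. By Lemma \ref{l:lowerZ}, $W(B_r)\ge1/2$. The test function $\one_{B_r}$ therefore gives $\gap\le n^Ce^{-cnr^3}$. \qed

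\section{Mixing Near Criticality}\label{s:near}

We now prove Theorem \ref{t:near}. Put $s=\max\{\xi,n^{-2/3}\}$. Since $\trel=n/\gap$, we must show that
\[
\gap=n^{o(1)}\min\{1,ns^2\}.
\]

\subsection{Upper Bound on the Relaxation Time}
Fix $0<\epsilon<\min\{a,1/3\}$ and take $\gamma$ much smaller than $\epsilon$. Suppose that $\gap\le n^{-\epsilon}\min\{1,ns^2\}$. The positive and negative parts of a corresponding eigenfunction have disjoint supports, and each has $I\le\gap$. Apply Proposition \ref{p:loc} to both. We obtain two centered functions with disjoint supports and
\[
I\le Cn^{-\epsilon}\min\{1,ns^2\}.
\]
By Proposition \ref{p:para}, they cannot both be centered in the disordered frame. So one of them, say $f$, is centered in the ordered frame with $h=H(t_\beta)$. By Proposition \ref{p:drift} and \eqref{e:hxi},
\begin{equation}\label{e:final}
\xi_++\nu(\bar\chi^2)\le Cn^{-\epsilon/3}s .
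\end{equation}
If $\xi\ge n^{-2/3}$, this is a contradiction.

Otherwise $s=n^{-2/3}$. Let $\zeta$ be a piecewise linear function of $\bar\chi$ that equals $1$ for $|\bar\chi|\le n^{-1/3}$ and $0$ for $|\bar\chi|\ge2n^{-1/3}$. By \eqref{e:final}, $\nu(|\bar\chi|\ge n^{-1/3}/2)\le Cn^{-\epsilon/3}$. So \eqref{e:cut} gives
\begin{equation}\label{e:final2}
I(\zeta f)\le Cn^{-1/3-\epsilon/3}.
\end{equation}
Let $\mu'$ be the measure \eqref{e:frame} with $h'=h+n^{-2/3}$ in place of $h$, and note that $h'\ge n^{-2/3}/2$. The ratio $\mu'/\mu$ is proportional to $\exp(-c'n^{1/3}\bar\chi)$ with $c'$ bounded. It therefore varies by only a bounded factor over the support of $\zeta f$ and the adjacent configurations. Hence \eqref{e:final2} also holds with respect to $\mu'$.

The change of field alters $X^R$ by at most $C^Rn^{-2/3}=o(\eta)$. So $\zeta f$ is centered in the ordered frame with field $h'$. Proposition \ref{p:drift}, applied to $\mu'$, yields
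\[
\tfrac12n^{-2/3}\le h'\le n^{C\gamma}\,n^{-2/3-\epsilon/6},
\]
which is again a contradiction.

\subsection{Lower Bound on the Relaxation Time}
A function of one spin shows that $\gap\le1$. For the other bound take $t=t_\beta$ and $r=\max\{\sqrt{|\xi|},n^{-1/3}\log n\}$. We have $\mu\propto e^{-hnS_1}W$ with $|h|\le Cr^2$. By Lemmas \ref{l:lowerZ} and \ref{l:upperZ},
\[
\mu(B_{2r})\le e^w\mu(B_r),\qquad w=Cnr^3 .
\]
Let $\zeta:\Omega\to[0,1]$ equal $1$ on $B_r$, vanish outside $B_{3r/2}$, and change by at most $C/(nr)$ when one spin changes. Put $f=e^{w\zeta}-1$. Then $\mu(f^2)\ge(e^w-1)^2\mu(B_r)\ge\mu(B_{2r})$. Since $w/(nr)=o(1)$,
\[
\cE(f)\le Cn\Big(\frac w{nr}\Big)^2\mu\big((f+1)^2\one_{B_{2r}}\big)\le Cnr^4\mu(f^2).
\]
The support of $f$ has measure at most $1/q$, so $\Var_\mu f\ge\frac12\mu(f^2)$. Thus $\gap\le Cnr^4\le Cns^2\log^4n$. This completes the proof of Theorem \ref{t:near}, and with it that of Theorem \ref{t:crit}. \qed

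\end{document}
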